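# Sharp uniform estimates for the Dunkl kernel and for Heckman–Opdam and spherical functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the size of the Dunkl kernel and of the Dunkl heat kernel, up to constant factors and uniformly in all real variables, for every finite reflection group and every positive multiplicity. We do the same for Heckman–Opdam hypergeometric functions, and hence for the spherical functions of every Riemannian symmetric space of noncompact type. This proves two conjectures of Graczyk and Sawyer. We also prove root-by-root upper bounds for all complex spectral parameters, show that they are optimal for the oscillatory Dunkl kernel, and deduce uniform decay of Jack polynomials on the torus.

## 1. Introduction

Baker and Forrester [BF] construct a $q$-analogue of the theory in which Dunkl and Cherednik operators govern the nonsymmetric Jack and Hermite polynomials and their generating kernel, the Dunkl kernel. The algebra of these eigenfunctions is well understood. Their size has remained unknown even at $q=1$; see the introduction of [La]. We treat this problem at $q=1$ for all root systems.

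### 1.1 Notation

Let $R$ be a root system spanning an $n$-dimensional Euclidean space $\mathfrak a\cong\mathfrak a^*$. Write $W$ for its reflection group, $e\in W$ for the identity, $R_+$ for the positive roots, $R_+^0$ for the indivisible ones, and $\mathfrak a_+$ for the open positive chamber. Extend the inner product bilinearly to $\mathfrak a_{\mathbb C}$.

Fix a $W$-invariant function $k:R\to(0,\infty)$. Put $k_{2\alpha}=0$ if $2\alpha\notin R$, and $\rho=\frac12\sum_{\alpha\in R_+}k_\alpha\alpha$. **Constants in $\lesssim$ and $\asymp$ depend only on $R$ and $k$**, unless stated otherwise.

For $R$ reduced, not necessarily crystallographic, the *Dunkl kernel* $f=E(\cdot,y)$ is the analytic solution of
$$\partial_\xi f(x)+\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\frac{f(x)-f(s_\alpha x)}{\alpha(x)}=\langle \xi,y\rangle f(x)\quad(\xi\in\mathfrak a),\qquad f(0)=1 .$$
For $R$ crystallographic, possibly nonreduced, the *Opdam–Cherednik kernel* $f=G_\lambda$ is the analytic solution of
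$$\partial_\xi f(x)+\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\frac{f(x)-f(s_\alpha x)}{1-e^{-\alpha(x)}}=\langle \xi,\lambda+\rho\rangle f(x)\quad(\xi\in\mathfrak a),\qquad f(0)=1 .$$
The equation with $\xi=x$ continues $G_\lambda$ along rays to the tube $\{|\operatorname{Im}\alpha(x)|<2\pi \text{ for all }\alpha\in R\}$.

The *Heckman–Opdam function* is $F_\lambda(x)=|W|^{-1}\sum_wG_\lambda(wx)$. The spherical functions of a symmetric space with restricted roots $\Sigma$ and multiplicities $m_\alpha$ are the $F_\lambda$ with $R=2\Sigma$ and $k_{2\alpha}=m_\alpha/2$.

Define
$$\Theta(x,y)=\prod_{\alpha\in R_+}\bigl(1+|\alpha(x)\alpha(y)|\bigr)^{-k_\alpha},$$
$$\Psi(x,\lambda)=\prod_{\alpha\in R^0_+}\frac{1+\alpha(x)}{1+\alpha(x)|\alpha(\lambda)|}\left(\frac{1+\alpha(x)}{1+\alpha(x)+\alpha(x)|\alpha(\lambda)|}\right)^{k_\alpha+k_{2\alpha}-1}.$$
Make $W$ a graph by joining $w$ to $s_\alpha w$ for every root $\alpha$. For $x,y\in\overline{\mathfrak a_+}$ put
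$$\Lambda_w(x,y)=\max_{w=w_0,w_1,\dots,w_l=e}\ \prod_{j=0}^{l-1}\frac1{1+\langle x,y-w_jy\rangle},$$
the maximum being over paths in this graph. Each factor is at most $1$, so only paths without repetition matter, and $\Lambda_e=1$.

### 1.2 Results

**Theorem A.** For all $x,y\in\overline{\mathfrak a_+}$ and $w\in W$,
$$E(x,wy)\asymp e^{\langle x,y\rangle}\,\Theta(x,y)\,\Lambda_w(x,y).$$
In particular, the Bessel function satisfies $|W|^{-1}\sum_wE(x,wy)\asymp e^{\langle x,y\rangle}\Theta(x,y)$.

Put $|k|=\sum_{\alpha\in R_+}k_\alpha$. The Dunkl heat kernel $H_t(x,y)$ is a constant multiple of $t^{-|k|-n/2}e^{-(|x|^2+|y|^2)/4t}E(x/2t,y)$. So for all $t>0$ and $x,y\in\overline{\mathfrak a_+}$,
$$H_t(x,wy)\asymp \frac{t^{-n/2}\,e^{-|x-y|^2/4t}}{\prod_{\alpha\in R_+}(t+\alpha(x)\alpha(y))^{k_\alpha}}\ \Lambda_w(x/t,y).$$

**Theorem B.**

1. For $x\in\mathfrak a$ and $y\in\mathfrak a_{\mathbb C}$,
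$$|E(x,y)|\lesssim\sum_{w\in W}e^{\operatorname{Re}\langle x,wy\rangle}\,\Theta(x,wy).$$
2. For $x,y\in\mathfrak a$,
$$\sum_{w\in W}|E(x,iwy)|\asymp\sum_{w\in W}\Theta(x,wy).$$

**Theorem C.**

1. For $x\in\overline{\mathfrak a_+}$ and $\lambda\in\mathfrak a_{\mathbb C}$,
$$|F_\lambda(x)|\lesssim\sum_{w\in W}e^{\operatorname{Re}\langle x,w\lambda-\rho\rangle}\,\Psi(x,w\lambda).$$
2. For $x,\lambda\in\overline{\mathfrak a_+}$,
$$F_\lambda(x)\asymp G_\lambda(x)\asymp e^{\langle x,\lambda-\rho\rangle}\,\Psi(x,\lambda).$$
3. Fix $c_0>0$. If $x\in\mathfrak a$ satisfies $|\alpha(x)|\le2\pi-c_0$ for all $\alpha\in R$, and $\lambda\in\mathfrak a_{\mathbb C}$, then
$$|G_\lambda(ix)|\lesssim_{c_0}\sum_{w\in W}\bigl|e^{i\langle x,w\lambda\rangle}\bigr|\,\Theta(x,w\lambda).$$

**Corollary D.** Let $E_\eta$ be the nonsymmetric Jack polynomial in $N$ variables with Jack parameter $1/k$. If $|z_1|=\dots=|z_N|=1$, then
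$$\frac{|E_\eta(z)|}{E_\eta(1^N)}\le C_{N,k}\sum_{w\in S_N}\prod_{a<b}\bigl(1+|z_a-z_b|\,|\eta_{w(a)}-\eta_{w(b)}|\bigr)^{-k}.$$
The same bound holds for symmetric Jack polynomials.

### 1.3 Previous results

*The Dunkl kernel.* Graczyk and Sawyer proved the Bessel function estimate of Theorem A in type $A$ and conjectured it in general [GS1]. Two-sided estimates for $E$ itself were known for $A_2$ [GS2] and for dihedral groups [AT]. For general $R$ there were three main results:

- Rösler and de Jeu found the asymptotics in regular directions [RJ].
- Dziubański and Hejna proved upper and lower heat kernel bounds with different Gaussian constants [DH].
- Langen proved upper bounds that are uniform in $x$, with constants depending on a fixed regular $y$ [La].

*Real spectral parameter.* The estimate for $F_\lambda$ in Theorem C(2) was known for $\lambda=0$ [An, Sch], and for fixed $\lambda$ with constants depending on $\lambda$ [NPP]. Graczyk and Sawyer conjectured the uniform statement and proved it in type $A$ and in rank one [GS3].

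*Oscillatory bounds.* The bounds of Duistermaat, Kolk and Varadarajan [DKV] and of Marshall [Ma] for spherical functions are sharp under regularity restrictions on one variable. Li treated $SL(3,\mathbb R)$ with $x$ bounded [Li]. Brumley, Marshall, Matz and Peterson proved a bound for all semisimple groups and obtained the expected sharp form for complex groups and tempered $\lambda$ [BMMP]. Li and Zhang proved root-by-root bounds for complex groups and for characters of compact groups [LZ]. Both of these sharp results concern $k=1$, where an explicit Weyl formula exists. Zhang suggested an extension to compact symmetric spaces [Zh].

What is new here is that the root system and the multiplicity are arbitrary, and the estimates are uniform in both variables with no regularity assumption. To my knowledge, Theorem C(1) and C(2) are new even for spherical functions of general real semisimple groups.

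### 1.4 Quoted facts and method

Besides standard properties of reflection groups, we use the following.

**(F1)** [Du, Mt, O1, O2] The kernels exist and depend analytically on both variables. We have $E(wx,wy)=E(x,y)$, $E(cx,y)=E(x,cy)$ and $F_{w\lambda}=F_\lambda$. The Knizhnik–Zamolodchikov system (2.1) below is integrable for every spectral parameter.

**(F2)** [RJ, Corollary 1 and Theorem 2] For $x,y\in\mathfrak a_+$ put $\Pi_t=\prod_{\alpha\in R_+}(t\alpha(x)\alpha(y))^{k_\alpha}$. There are constants $b_w$, independent of $x,y$ and with $b_e\ne0$, such that as $t\to\infty$,
$$\Pi_t\,e^{-it\langle x,wy\rangle}E(tx,iwy)\to b_w,\qquad \Pi_t\,e^{-t\langle x,y\rangle}E(tx,y)\to|b_e| .$$

**(F3)** [HS] For $x\in\mathfrak a_+$ and generic $\lambda\in\mathfrak a_+$, the Harish-Chandra expansion gives
$$\lim_{t\to\infty}e^{t\langle x,\rho-\lambda\rangle}F_\lambda(tx)=\mathbf c(\lambda)=C_k\prod_{\alpha\in R_+}\frac{\Gamma(\langle\lambda,\alpha^\vee\rangle+\frac12k_{\alpha/2})}{\Gamma(\langle\lambda,\alpha^\vee\rangle+\frac12k_{\alpha/2}+k_\alpha)},$$
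where $C_k>0$ and $k_{\alpha/2}=0$ if $\alpha/2\notin R$. By Stirling's formula, $\mathbf c(\lambda)\asymp\lim_{t\to\infty}\Psi(tx,\lambda)$.

Following [dJ, RJ], we restrict the system to a ray. In the rational case this describes a Markov chain on the graph $W$; compare [JJLW]. As time increases, $W$ breaks into smaller and smaller clusters. There are two new points. Clusters decouple to all orders, even when non-adjacent vertices have the same exponent (Proposition 3.2). Also, all vertices of a cluster have essentially the same decay rate (Lemma 4.1). Lower bounds come from running the upper bound from a finite time to infinity and comparing with (F2) and (F3).

The formal projections below are borrowed from adiabatic theory [Ne], and the coordinates in Section 3 from [DP]. The weights $m_w$ are suggested by Schapira's estimate of $G_0$ [Sch]. A path factor similar to $\Lambda_w$ appears in [DH].

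## 2. The system along a ray

By continuity we may assume that $x\in\mathfrak a_+$ and that $y\in\mathfrak a_{\mathbb C}$ is regular, meaning $\alpha(y)\neq0$ for all roots. We treat three cases together.

| Case | $\varepsilon$ | $h_w(x)$ |
|---|---|---|
| (R) rational | $0$ | $E(x,wy)$ |
| (T) trigonometric | $1$ | $e^{\rho(x)}G_y(w^{-1}x)$ |
| (C) compact | $i$ | $e^{i\rho(x)}G_{-iy}(iw^{-1}x)$ |

Put $q_\alpha(x)=\varepsilon/(e^{\varepsilon\alpha(x)}-1)$, read as $1/\alpha(x)$ when $\varepsilon=0$. We have $\rho+w\rho=\sum_{\alpha>0,\,w^{-1}\alpha>0}k_\alpha\alpha$. Hence the defining equations become
$$\partial_\xi h=(D_\xi+B_\xi(x))h,\tag{2.1}$$
where $D_\xi=\operatorname{diag}(\langle\xi,wy\rangle)_{w\in W}$ and
$$(B_\xi h)_w=\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\Bigl[q_\alpha(x)(h_{s_\alpha w}-h_w)+\varepsilon\,\mathbf 1_{\{w^{-1}\alpha>0\}}\,h_{s_\alpha w}\Bigr].$$

Write $h(t)$ for $h(tx)$. Put $D_w=\langle x,wy\rangle$, $D=\operatorname{diag}(D_w)$ and $B(t)=B_x(tx)$. Then
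$$h'=(D+B(t))h,\qquad h(0)=(1,\dots,1).\tag{2.2}$$
In case (C) we only consider times with $t\alpha(x)\le2\pi-c_0$ for all $\alpha\in R_+$, and constants may depend on $c_0$.

Let $K=\max_{\alpha\in R^0_+}(k_\alpha+2k_{2\alpha})$ in case (T), and $K=0$ otherwise. Define
$$m_w(t)=\prod_{\alpha\in R^0_+,\ w^{-1}\alpha>0}(1+Kt\alpha(x)),\qquad \|v\|_p=\max_w\frac{|v_w|}{m_w(p)} .$$
The subscript $p$ is a time. The associated operator norm is $\|M\|_p=\max_w\sum_u|M_{wu}|\,m_u(p)/m_w(p)$.

**Lemma 2.1.** Let $\alpha\in R_+^0$, $w^{-1}\alpha>0$ and $u=s_\alpha w$. Then
$$1+Kt\alpha(x)\le m_w(t)/m_u(t)\le(1+Ct\alpha(x))^C,$$
with equality on the left if $w^{-1}\alpha$ is simple.

*Proof.* Put $z=tw^{-1}x$, $\beta=w^{-1}\alpha$ and $f(s)=1+K\max(s,0)$. Then $\beta(z)=t\alpha(x)>0$ and
$$m_w=\prod_{\gamma\in R_+^0}f(\gamma(z)),\qquad m_u=\prod_{\gamma\in R_+^0}f(\gamma(s_\beta z)).$$
The upper bound follows from $|z-s_\beta z|\lesssim t\alpha(x)$.

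The roots $\gamma>0$ with $s_\beta\gamma>0$ are permuted by $s_\beta$, so they contribute equally to both products. If $\gamma>0$ and $s_\beta\gamma<0$, then $\langle\gamma,\beta\rangle>0$, so $\gamma(s_\beta z)\le\gamma(z)$. The root $\gamma=\beta$ contributes the ratio $1+Kt\alpha(x)$, and it is the only such root when $\beta$ is simple. ∎

The $d$-th derivative of $t\mapsto\alpha(x)q_\alpha(tx)$ is $O(t^{-1-d})$, with an extra factor $e^{-t\alpha(x)/2}$ in case (T). The $t$-independent part of $B$ is controlled by the lower bound of Lemma 2.1 in case (T), and by $t\alpha(x)\le 2\pi$ in case (C). Therefore
$$\|\partial_t^dB(t)\|_p\lesssim_d p^{-1-d}\qquad(0<p\le t).\tag{2.3}$$

## 3. Decoupling

Let $\hbar$ be a formal variable. By (F1), applied with $y/\hbar$, the operators $\nabla_\xi=\partial_\xi-\hbar^{-1}D_\xi-B_\xi$ commute with each other. For $I\subset W$, let $1_I$ be the coordinate projection.

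**Lemma 3.1.** There are formal matrix series $P_I=\sum_{j\ge0}\hbar^jP_{I,j}(x,y)$ such that
$$P_{I,0}=1_I,\quad P_\emptyset=0,\quad P_W=1,\quad P_IP_{I'}=P_{I\cap I'},\quad[\nabla_\xi,P_I]=0\ \text{ for all }\xi .$$
The entries of $P_{I,j}$ are polynomials in the $q_\alpha(x)$ and the $\alpha(y)^{\pm1}$, homogeneous of degree $-j$ in $y$.

*Proof.* Choose $\xi$ so that the numbers $\langle\xi,wy\rangle$ are distinct. Then $\operatorname{ad}D_\xi$ is invertible on off-diagonal matrices. Successive conjugations by matrices $1+\hbar^jM_j(x)$, $j\ge1$, therefore make $\nabla_\xi$ diagonal to all orders. Conjugating $1_I$ back gives series $P_I$ that satisfy the algebraic relations and commute with this $\nabla_\xi$.

For another direction $\xi'$, put $Q=[\nabla_{\xi'},P_I]$. Then $[\nabla_\xi,Q]=0$ and $Q=P_IQ+QP_I$. By the first relation, the lowest nonzero coefficient of $Q$ would commute with $D_\xi$, and so be diagonal. By the second, its diagonal would vanish. Hence $Q=0$.

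Dropping $I$ from the notation, we now have, for every direction $\xi$,
$$[D_\xi,P_{j+1}]=\partial_\xi P_j-[B_\xi,P_j],\qquad 1_IP_{j+1}+P_{j+1}1_I-P_{j+1}=-\sum_{l=1}^jP_lP_{j+1-l}.\tag{3.1}$$
Consider blocks relative to $W=I\sqcup I^c$. For $\xi$ as chosen, the first equation determines the off-diagonal blocks of $P_{j+1}$, and the second determines the diagonal blocks. So $P_I$ does not depend on the choice of $\xi$.

The algebra generated by the $q_\alpha$ is stable under differentiation. Expand an entry of $P_j$ in a linear basis of this algebra. By (3.1), the coefficients are rational functions of $y$, homogeneous of degree $-j$, whose denominators are products of forms $\langle\xi,wy-uy\rangle$. A suitable $\xi$ exists for every regular $y$, so their poles lie only on root hyperplanes. ∎

Call $|D_w-D_u|$ the *gap* of an edge $wu$. For $u=s_\alpha w$ it is comparable to $\alpha(x)|\alpha(wy)|$. The point of the next proposition is that its hypothesis concerns edges only.

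**Proposition 3.2.** Suppose that every edge between $I$ and $I^c$ has gap at least $\delta>0$. Then
$$\|\partial_t^dP_{I,j}(tx,y)\|_p\lesssim_{d,j}p^{-d}(p\delta)^{-j}\qquad(0<p\le t).\tag{3.2}$$

*Proof.* **Step 1: a stronger hypothesis.** Suppose $|D_w-D_u|\ge\delta$ for *all* $w\in I$ and $u\notin I$. Then (3.2) follows by induction on $j$, for all $d$ at once, from (2.3) and from (3.1) with $\xi=x$, evaluated at the point $tx$.

**Step 2: coordinates.** In the general case we may take $\delta=1$, by homogeneity in $y$. Fix indices $w_*,u_*\in W$. We must bound
$$f=p^{d+j}\,\frac{m_{u_*}(p)}{m_{w_*}(p)}\,\partial_t^d\bigl(P_{I,j}(tx,y)\bigr)_{w_*u_*}.$$
Both $f$ and $D$ are invariant under the scaling $(x,y,p,t)\mapsto(cx,y/c,p/c,t/c)$ with $c>0$. Suppose that $|f|\to\infty$ along a sequence of data satisfying the hypothesis.

For each term, choose positive roots $\gamma_1,\dots,\gamma_n$ successively, with $|\gamma_b(y)|$ minimal among the roots outside the span of $\gamma_1,\dots,\gamma_{b-1}$. The numbers $|\gamma_b(y)|$ are nondecreasing in $b$. If $b$ is the least index such that a root $\alpha$ lies in the span of $\gamma_1,\dots,\gamma_b$, then $|\alpha(y)/\gamma_b(y)|\ge1$. Choose $\beta_1,\dots,\beta_n$ in the same way for $x$.

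List the numbers
$$\beta_a(x)\ \ (1\le a\le n),\qquad|\gamma_b(y)|^{-1}\ \ (1\le b\le n),\qquad1/t,\qquad1/p$$
in increasing order as $\zeta_1\le\dots\le\zeta_{2n+2}$, with $1/t$ placed before $1/p$. Put $r_l=\zeta_l/\zeta_{l+1}$. After passing to a subsequence, the two bases and the ordering are fixed, and the $r_l$ and the phases $\arg\gamma_b(y)$ converge. These ratios and phases are coordinates for the data modulo scaling.

Let $\mathcal B$ be a small closed box around the limit point in $[0,1]^{2n+1}\times(\mathbb R/2\pi\mathbb Z)^n$. Call a smooth nonvanishing function on $\mathcal B$ a *unit*. The quotients $\alpha(y)/\gamma_b(y)$ above are smooth near the limit point and nonzero there. So they are units if $\mathcal B$ is small, and the same holds for $x$.

Normalize $t=1$. Then each of $p$, $\alpha(x)$, $p\alpha(x)$ and $\alpha(y)$ is a unit multiplied or divided by a monomial in the $r_l$. In particular, points of $\mathcal B$ with all $r_l>0$ correspond to data with $x\in\mathfrak a_+$, $y$ regular and $p\le t$. In case (C) we shrink $\mathcal B$ so that $\alpha(x)\le2\pi-c_0/2$ on it.

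The functions $\alpha(x)q_\alpha(x)$ are smooth on $\mathcal B$. In case (T) this is because both $\psi(s)=s/(e^s-1)$ and $\psi(1/s)$ are smooth on $[0,\infty)$. Also, $1+Kp\alpha(x)$ is a unit times a Laurent monomial. Lemma 3.1 now gives
$$f=\tilde f\Big/\prod_{l\in\mathcal L}r_l^M,$$
where $\tilde f$ is smooth on $\mathcal B$, $M\ge 1$ is an integer, and $\mathcal L$ is the set of $l$ with $r_l\to0$ along the sequence.

It suffices to prove the following claim.

> For each $l\in\mathcal L$, and for a dense set of fixed values of the other coordinates, $f$ stays bounded as $r_l\to0$.

Indeed, the derivatives $\partial_{r_l}^a\tilde f$ with $a<M$ then vanish on the whole face $r_l=0$. Taylor's formula gives $\tilde f=O(\prod_{l\in\mathcal L}r_l^M)$. So $f$ is bounded on $\mathcal B$, a contradiction.

**Step 3: proof of the claim.** Fix $l\in\mathcal L$. Call $\beta_a$ *small* if $\beta_a(x)$ is listed among $\zeta_1,\dots,\zeta_l$. Call $\gamma_b$ *small* if $|\gamma_b(y)|^{-1}$ is listed among $\zeta_{l+1},\dots,\zeta_{2n+2}$. Let $X\subset\mathfrak a$ be the common kernel of the small $\beta_a$, and $X'$ that of the other $\beta_a$. Define $Y$ and $Y'$ likewise from the $\gamma_b$.

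Now normalize $\zeta_l=1$, fix the other coordinates, and let $s=1/r_l\to\infty$. Then
$$x=x_0+sx_1,\qquad y=y_0+s^{-1}y_1,$$
with fixed $x_0\in X'$, $x_1\in X$, $y_0\in Y_{\mathbb C}$ and $y_1\in Y'_{\mathbb C}$. Thus
$$D_w-D_u=s\langle x_1,(w-u)y_0\rangle+\bigl[\langle x_0,(w-u)y_0\rangle+\langle x_1,(w-u)y_1\rangle\bigr]+O(1/s).\tag{3.3}$$

Let $w\in I$ and $u\notin I$. Suppose the bilinear form $\langle\cdot,(w-u)\,\cdot\rangle$ vanished on all three of $X\times Y$, $X'\times Y$ and $X\times Y'$. Then $(w-u)Y=0$ and $(w^{-1}-u^{-1})X=0$, so $uw^{-1}$ fixes $X+wY$ pointwise. By Steinberg's theorem, $uw^{-1}$ is a product of reflections in roots vanishing on $X+wY$.

This gives a path from $w$ to $u$. On each of its edges $(v,s_\alpha v)$, the root $\alpha$ vanishes on $X$ and $v^{-1}\alpha$ vanishes on $Y$. So $\alpha$ is a combination of small $\beta_a$, and $v^{-1}\alpha$ is a combination of small $\gamma_b$. Along the *original sequence*, the gap of this edge is therefore $O(\zeta_l/\zeta_{l+1})$, which tends to $0$. But some edge of the path joins $I$ to $I^c$ and has gap at least $1$. Hence the three restrictions of the form do not all vanish.

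As the other coordinates vary, the pairs $(x_0,y_0)$ and $(x_1,y_1)$ vary independently. Each fills an open set, up to the scaling $(x_a,y_a)\mapsto(cx_a,y_a/c)$. These scalings do not affect whether the first two coefficients in (3.3) vanish. So for generic values of the other coordinates, and for all $w\in I$ and $u\notin I$, those two coefficients are not both zero. Then $|D_w-D_u|$ is bounded below as $s\to\infty$, and Step 1 shows that $f$ stays bounded. ∎

## 4. Decay rates

For $u\ne w$, let $\delta(u,w)$ be the minimum, over paths from $u$ to $w$, of the largest gap on the path. Put $\delta(w,w)=0$. This is an ultrametric, and $|D_u-D_w|\le|W|\,\delta(u,w)$. In particular, on an edge $\delta$ is comparable to the gap.

Choose a real vector $y'$ with $|\alpha(y')|\asymp|\alpha(y)|$ for all roots. One can take $y'=\operatorname{Re}(e^{i\vartheta}y)$, with $\vartheta$ outside finitely many short arcs. For real $y$ take $y'=y$.

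**In case (T) we assume from now on that $y'\in\mathfrak a_+$.** This can be arranged by replacing $y$ by a $W$-conjugate, which does not change $F_y$. Define $y''\in\mathfrak a_+$ by $\beta(y'')=\min(1,\beta(y'))$ for simple roots $\beta$. Then $|\alpha(y'')|\asymp\min(1,|\alpha(y)|)$ for all roots. In cases (R) and (C), put $y''=0$.

Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Set
$$\kappa_w(t)=\sum_{\alpha\in R_+}k_\alpha\Bigl[\chi\bigl(t|\alpha(x)\alpha(wy')|\bigr)-\chi\bigl(t|\alpha(x)\alpha(wy'')|\bigr)\Bigr],$$
$$\nu^\pm_w(t)=\sum_{\alpha\in R^0_+}\chi\bigl(\pm t\,\alpha(x)\alpha(wy'')\bigr).$$

**Lemma 4.1.** We have $|\kappa_u(t)-\kappa_w(t)|+|\nu_u^\pm(t)-\nu_w^\pm(t)|\lesssim\min(1,t\delta(u,w))$.

*Proof.* For $\xi,\eta\in\mathfrak a$, consider
$$\Phi(\xi,\eta)=\sum_{\beta\in R_+}c_\beta\,\phi(\beta(\xi)\beta(\eta)),$$
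where $c$ is $W$-invariant, $\phi$ is smooth and $\phi'$ has compact support. The summand is unchanged under $\beta\mapsto-\beta$, so $\Phi(v\xi,v\eta)=\Phi(\xi,\eta)$ for $v\in W$. For $s=s_\alpha$ it follows that
$$2\bigl[\Phi(\xi,\eta)-\Phi(\xi,s\eta)\bigr]=\Phi(\xi,\eta)-\Phi(s\xi,\eta)-\Phi(\xi,s\eta)+\Phi(s\xi,s\eta).$$
The mixed derivative $\partial_a\partial_b\,\phi(ab)=\phi'(ab)+ab\,\phi''(ab)$ is bounded. Hence the right side is $O(|\alpha(\xi)\alpha(\eta)|)$.

Apply this with $\xi=tx$ and $\eta=wy'$ or $wy''$. Across an edge, $\kappa$ and $\nu^\pm$ change by at most a constant times $t$ times the gap. Now sum along a path, and note that $\kappa$ and $\nu^\pm$ are bounded. ∎

Define
$$a_w(t)=\exp\Bigl(-\int_0^t(\kappa_w+\nu^+_w)\frac{ds}s\Bigr),\qquad\omega_w(t)=\frac{m_e(t)}{m_w(t)}\exp\Bigl(-\int_0^t\nu_w^-\frac{ds}s\Bigr),\qquad A_w=\omega_wm_wa_w .$$
By Lemma 4.1 there is $L=L(R,k)>0$ such that each of the families $f_w=a_w$, $f_w=\omega_wm_w$ and $f_w=A_w$ satisfies
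$$\frac{f_u(t)/f_u(\tau)}{f_w(t)/f_w(\tau)}\le\varrho_{uw}^L,\qquad\varrho_{uw}:=\frac{1+t\delta(u,w)}{1+\tau\delta(u,w)}\qquad(0\le\tau\le t).\tag{4.1}$$
All these functions equal $1$ at time $0$.

We have $\exp\int_0^t\chi(sb)\,ds/s\asymp1+t\max(b,0)$. In cases (R) and (C) this gives
$$\omega_w=1,\qquad A_w(t)=a_w(t)\asymp\Theta(tx,wy).\tag{4.2}$$
In case (T), $\alpha(wy'')$ has the sign of $w^{-1}\alpha$. Using $1+a\min(1,b)\asymp(1+a)(1+ab)/(1+a+ab)$ for $a,b\ge0$, we get
$$\omega_w(t)\asymp\prod_{\alpha\in R_+^0,\ w^{-1}\alpha<0}\frac{1+t\alpha(x)}{1+t\alpha(x)\min(1,|\alpha(wy)|)},\qquad A_w(t)\asymp\Psi(tx,wy).\tag{4.3}$$
In all cases $\omega_e=1$, and
$$1\lesssim\omega_w(p)\lesssim\omega_w(t)\qquad(p\le t).\tag{4.4}$$

Let $K_0\ge1$ be a constant, to be fixed in Section 5. Write $u\sim_tw$ if $t\delta(u,w)<K_0$. The equivalence classes are the *clusters* at time $t$.

**Lemma 4.2.** Put
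$$\sigma_w(t)=t\Bigl[\operatorname{Re}B_{ww}+\sum_{u\sim_tw,\ u\ne w}|B_{wu}|\frac{m_u}{m_w}-\frac{m_w'}{m_w}\Bigr].$$
Then $\sigma_w+\kappa_w+\nu_w^+\le\mathcal E(t)$ for all $w$, where $\mathcal E\ge0$ and $\int\mathcal E(t)\,dt/t\lesssim_{K_0}1$.

*Proof.* All the terms are sums over roots. Consider the joint contribution of $\alpha\in R_+^0$ and of $2\alpha$, if that is a root. It is always bounded, by (2.3). Put
$$b=t\alpha(x),\qquad g=b\,|\alpha(wy)|,\qquad k'=k_\alpha+k_{2\alpha},\qquad\iota=\mathbf 1_{\{w^{-1}\alpha>0\}}.$$
If $g$ is small enough then $s_\alpha w\sim_tw$, and if $g$ is large enough then $s_\alpha w\not\sim_tw$.

In case (T) we have $t|\alpha(x)\alpha(wy'')|\asymp\min(b,g)$. Lemma 2.1 gives the following contributions, up to errors $O(\min(b,1/b))$.

| Range | To $\sigma_w$ | To $\kappa_w+\nu_w^+$ |
|---|---|---|
| $b$ small, $g$ small | $-k'+k'=0$ | $0$ |
| $b$ small, $g$ large | $-k'$ | $k'$ |
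| $b$ large, $g$ small | at most $\iota(k_\alpha+2k_{2\alpha})/K-\iota\le0$ | $0$ |
| $b$ large, $g$ large | $-\iota$ | $\iota$ |

In case (R) the first two rows hold exactly, for every $b$. In case (C) they hold with error $O(b)$, and $b\le2\pi$.

So in every case the contribution is at most $C\min(b,1/b)+C\min(g,1/g)$. This also covers the intermediate ranges of $b$ and $g$. Since $b$ and $g$ are proportional to $t$, the integral of this bound against $dt/t$ is at most $4C$. ∎

## 5. The propagation estimate

**Proposition 5.1.** There is an invertible matrix function $U(t)$ such that $v(t)=U(t)h(t)$ has the following properties.

(a) $\|U(t)^{\pm1}\|_t\lesssim1$. In case (R), $U(t)\to1$ as $t\to\infty$.

(b) $\max_w|h_w(t)|\lesssim\max_w\omega_w(t)|v_w(t)|$.

(c) For $0<\tau\le t$,
$$|v_w(t)|\lesssim\|h(\tau)\|_\tau\;m_w(t)\,\frac{a_w(t)}{a_w(\tau)}\,\theta_w(t),\qquad\theta_w(t):=\max_u\ e^{(t-\tau)\operatorname{Re}D_u}\varrho_{uw}^{-L}.$$

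*Proof.* **Construction of $U$.** Let $\delta_1>\dots>\delta_J$ be the nonzero values of the ultrametric. Let $\mathcal P_j$ be the partition of $W$ defined by $\delta(u,w)<\delta_j$, and let $\mathcal P_0=\{W\}$. Proposition 3.2 applies to each class of $\mathcal P_j$, with $\delta=\delta_j$. Within a class of $\mathcal P_{j-1}$ we have $\delta(u,w)\le\delta_j$.

Along the ray, define formal series
$$S_j=\sum_{I\in\mathcal P_j}1_IP_I,\qquad B_j=\sum_{I\in\mathcal P_j}1_IBS_j^{-1}1_I,\qquad U_j=S_jS_{j-1}^{-1}.$$
Here $S_j=1+O(\hbar)$, $S_0=1$ and $B_0=B$.

If $I$ is a union of classes of $\mathcal P_j$, then $S_jP_I=1_IS_j$. Hence $U_j$ is block diagonal for $\mathcal P_{j-1}$. From $P_I'=[\hbar^{-1}D+B,P_I]$ we get $S_j'+S_j(\hbar^{-1}D+B)=(\hbar^{-1}D+B_j)S_j$, and therefore
$$U_j'+U_j(\hbar^{-1}D+B_{j-1})=(\hbar^{-1}D+B_j)U_j.\tag{5.1}$$

By (2.3) and (3.2), for $p\le t$ the coefficient of $\hbar^l$ in $U_j(t)$ is $O_l((p\delta_j)^{-l})$ in the norm $\|\cdot\|_p$. The coefficients of $\hbar^l$ in $U_j'$, $B_j$ and $B_{j-1}$ are $O_l(p^{-1}(p\delta_j)^{-l})$.

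Fix an integer $N\ge2L+1$. Let $\bar U_j$ and $\bar B_j$ be obtained by discarding the powers above $\hbar^N$ and setting $\hbar=1$. Put $t_j=K_0/\delta_j$, $t_0=0$ and $t_{J+1}=\infty$. Fix $K_0$ so large that
$$\|\bar U_j(t)-1\|_p\le C(p\delta_j)^{-1}\le\tfrac12\qquad(t_j\le p\le t).\tag{5.2}$$

In the truncated form of (5.1), the terms of order below $N$ cancel, and the remaining terms do not involve $D$. So for $t\ge t_j$,
$$\bar U_j'+\bar U_j(D+\bar B_{j-1})=(D+\bar B_j)\bar U_j+Z_j,\qquad\|Z_j\|_t\lesssim t^{-1}(t\delta_j)^{-N},$$
and $Z_j$ is block diagonal for $\mathcal P_{j-1}$.

For $t_r\le t<t_{r+1}$, set $U=\bar U_r\cdots\bar U_1$, with $U=1$ when $r=0$. Part (a) follows from (5.2). On this interval,
$$v'=\Bigl(D+\bar B_r+\sum_{j=1}^rQ_j\Bigr)v,\qquad Q_j=\bar U_r\cdots\bar U_{j+1}\,Z_j\,\bar U_j^{-1}\cdots\bar U_r^{-1}.\tag{5.3}$$
The matrices in (5.3) have two properties.

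- $Q_j$ is block diagonal for $\mathcal P_{j-1}$, and $\|Q_j\|_t\lesssim t^{-1}(t\delta_j)^{-N}$.
- $\bar B_r$ is block diagonal for $\mathcal P_r$, whose classes are the clusters at time $t$. It differs from the block diagonal part of $B$ by $O(t^{-1}(t\delta_r)^{-1})$ in $\|\cdot\|_t$. For $r=0$ the difference is zero.

**Proof of (b).** Put $[z]_p=\max_w\omega_w(p)|z_w|$. By (4.1), the numbers $\omega_w(t_j)m_w(t_j)$ are comparable within each class of $\mathcal P_{j-1}$. Together with (5.2) for $p=t_j$, this shows that the block diagonal matrix $\bar U_j(t)^{-1}$ is bounded for the norm $[\cdot]_{t_j}$. Evaluating all matrices and $h$ at time $t$, and using (4.4), we get
$$\max_w|h_w|\lesssim[h]_{t_1}\lesssim[\bar U_1h]_{t_1}\lesssim[\bar U_1h]_{t_2}\lesssim\dots\lesssim[v]_{t_r}\lesssim[v]_t .$$
For $r=0$, (b) follows directly from (4.4).

**Proof of (c).** We need two properties of $\theta$.

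First, $\log\theta_w(t)-(t-\tau)\operatorname{Re}D_w$ is a maximum of convex functions of $t$. It is nonnegative, as the term $u=w$ shows, and it vanishes at $t=\tau$. So it is nondecreasing, and $\theta_w'/\theta_w\ge\operatorname{Re}D_w$ almost everywhere.

Second, $\varrho_{uw}\ge1$ is a nondecreasing function of the ultrametric. Hence $\varrho_{u'w}\le\varrho_{u'u}\varrho_{uw}$, and so $\theta_u\le\varrho_{uw}^L\theta_w$.

Put $\mu_w=m_w\theta_w\,a_w/a_w(\tau)$ and $V(t)=\max_w|v_w|/\mu_w$. By (4.1) and the second property,
$$\frac{\mu_u}{\mu_w}\le\frac{m_u}{m_w}\bigl(1+t\delta(u,w)\bigr)^{2L}.\tag{5.4}$$
The last factor is $1+O(t\delta(u,w))$ within a cluster. It is $O((t\delta_j)^{2L})$ on the nonzero entries of $Q_j$.

Between consecutive times $t_j$, the function $V$ is locally Lipschitz. Differentiate at an index attaining the maximum. The term $\operatorname{Re}D_w$ is absorbed by the first property of $\theta$. From (5.3), (5.4) and (2.3) we obtain, almost everywhere,
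$$\frac{tV'}{V}\le\max_w(\sigma_w+\kappa_w+\nu_w^+)+C\sum_{(u,w):\,u\sim_tw}t\delta(u,w)+C\sum_{j:\,t_j\le t}(t\delta_j)^{-1}.$$
The first term is at most $\mathcal E(t)$, by Lemma 4.2. The other two also have bounded integral against $dt/t$.

At time $t_j$, the vector $v$ is multiplied by $\bar U_j(t_j)$. This matrix is block diagonal for $\mathcal P_{j-1}$, so by (5.2) and (5.4) it increases $V$ by at most a bounded factor. The number of such times is bounded. Therefore $V(t)\lesssim V(\tau)=\|v(\tau)\|_\tau\lesssim\|h(\tau)\|_\tau$. ∎

## 6. Proofs of the theorems

### 6.1 Upper bounds

Let $\tau\to0$ in Proposition 5.1(c), so that $\|h(\tau)\|_\tau\to1$. By part (b) and (4.1),
$$\max_w|h_w(t)|\lesssim\max_{w,u}\frac{A_w(t)\,e^{t\operatorname{Re}D_u}}{(1+t\delta(u,w))^{L}}\le\max_uA_u(t)\,e^{t\operatorname{Re}D_u}.$$
Take $t=1$ and use (4.2) and (4.3). Cases (R), (T) and (C) give Theorems B(1), C(1) and C(3) respectively. In B(1) and C(3), the components $h_w$ cover all chambers, and the right sides are $W$-invariant in $x$. ∎

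### 6.2 Real parameters and Theorem C(2)

Let $x,y\in\mathfrak a_+$, in case (R) or (T). By continuity we may take $y$ generic. Put
$$d_w=D_e-D_w\ge0,\qquad f(t)=e^{-tD_e}h(t),$$
so that $f_w'=-d_wf_w+(Bf)_w$. The off-diagonal entries of $B$ are nonnegative and $f(0)=(1,\dots,1)$, so $f>0$.

Removing the letters of a reduced word for $u$ from the right gives a path from $u$ to $e$ of length at most $|R_+|$. Call it a *descending path*. Each of its steps goes from $s_\alpha w$ to $w$, where $\alpha>0$ and $w^{-1}\alpha$ is simple. So $d$ decreases along it, and $\delta(u,e)\le d_u$. In particular $\varrho_{ue}\le1+(t-\tau)d_u$.

Proposition 5.1(a),(c) and (4.1) now give, for $\tau\le t$,
$$\|f(t)\|_t\lesssim\|f(\tau)\|_\tau\max_u\frac{a_u(t)}{a_u(\tau)}e^{-(t-\tau)d_u}\lesssim\|f(\tau)\|_\tau\frac{a_e(t)}{a_e(\tau)} .$$
Thus $\|f(t)\|_t/a_e(t)$ is nonincreasing up to a constant factor. It tends to $1$ as $t\to0$. It is also at least $\max_wf_w(t)/A_e(t)$, because $m_w\le m_e$ and $A_e=m_ea_e$. By (F2) or (F3), the lower limit of this last quantity as $t\to\infty$ is $\gtrsim1$. Consequently
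$$\|f(t)\|_t\asymp a_e(t)\qquad\text{for all }t>0.\tag{6.1}$$

We now transfer the lower bound to the component $e$. The functions $a_e$ and $m_w$ change by bounded factors when $t$ is doubled. Duhamel's formula on $[\tau/2,\tau]$, with (2.3) and (6.1), gives
$$\frac{f_w(\tau)}{m_w(\tau)}\lesssim\frac{a_e(\tau)}{1+\tau d_w}.$$
So the maximum defining $\|f(\tau)\|_\tau$ is attained at some $u$ with $\tau d_u\lesssim1$.

Let $u=u_0,\dots,u_l=e$ be a descending path. For a step from $s_\alpha w$ to $w$, the equality case of Lemma 2.1 gives
$$tB_{w,s_\alpha w}\gtrsim1+Kt\alpha(x)=m_w/m_{s_\alpha w}.$$
Hence on $[\tau,2\tau]$ the functions $\phi_j(t)=f_{u_j}(t)/m_{u_j}(\tau)$ satisfy
$$\tau\phi_0'\ge-C\phi_0,\qquad\tau\phi_j'\ge-C\phi_j+C^{-1}\phi_{j-1}\quad(j\ge1).$$
Integrating successively gives $\phi_l(2\tau)\gtrsim\phi_0(\tau)\gtrsim a_e(\tau)$. Since $\tau$ is arbitrary, this and (6.1) prove
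$$f_e(t)\asymp A_e(t),\qquad0<f_w(t)\lesssim A_e(t).\tag{6.2}$$
In case (T), with $t=1$, this is Theorem C(2). ∎

### 6.3 Theorem A

In case (R) we have $A_e=a_e$, and (2.2) gives
$$f_w(t)=2^{-|k|}e^{-td_w/2}f_w(t/2)+\int_{t/2}^t\Bigl(\frac st\Bigr)^{|k|}e^{-(t-s)d_w}\sum_{\alpha\in R_+}k_\alpha f_{s_\alpha w}(s)\,\frac{ds}s.\tag{6.3}$$
Note that $\int_{t/2}^te^{-(t-s)d_w}\,ds/s\asymp(1+td_w)^{-1}$. Write $\Lambda_w=\Lambda_w(tx,y)$. All comparison functions below change by bounded factors on $[t/2,t]$.

For the lower bound, start from $f_e\gtrsim a_e$ and apply (6.3) along each path without repetition. This gives $f_w\gtrsim a_e\Lambda_w$.

For the upper bound, the definition of $\Lambda_w$ and the descending path give
$$\Lambda_w\ge(1+td_w)^{-1}\Lambda_{s_\alpha w},\qquad\Lambda_w\ge(1+td_w)^{-|R_+|}\gtrsim e^{-td_w/2}.\tag{6.4}$$
Let $\Gamma_{w,j}$ be the maximum of $\prod_{l<j}(1+td_{w_l})^{-1}$ over all paths $w=w_0,\dots,w_j$, with any endpoint and with repetitions allowed. Then
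$$f_w\lesssim_ja_e\,(\Lambda_w+\Gamma_{w,j}).$$
For $j=0$ this is (6.2), and the inductive step follows from (6.3) and (6.4).

Take $j=|W||R_+|$. On any such path, some vertex $u$ occurs at least $|R_+|$ times among $w_0,\dots,w_{j-1}$. By (6.4), the factors from its first occurrence onward have product at most $\Lambda_u$. So the whole product is at most $\Lambda_w$, and $\Gamma_{w,j}\le\Lambda_w$.

Thus $f_w\asymp a_e\Lambda_w$. At $t=1$ this is Theorem A. ∎

### 6.4 Theorem B(2)

The upper bound follows from B(1). For the lower bound we may assume $x,y\in\mathfrak a_+$.

We first show that all the constants $b_w$ in (F2) are nonzero. For $\operatorname{Re}\zeta\ge0$ put $z=iwy+\zeta y$ and, with principal powers,
$$\varphi_t(\zeta)=e^{-t\langle x,z\rangle}E(tx,z)\prod_{\alpha\in R_+}\bigl(t\alpha(x)\alpha(z)\bigr)^{k_\alpha}.$$
These functions are holomorphic in the open half-plane and continuous on its closure. They are uniformly bounded by B(1), because $\operatorname{Re}z\in\overline{\mathfrak a_+}$ and $\prod_\alpha|\alpha(z)|^{k_\alpha}$ is $W$-invariant.

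If $s$ is real and $wy+sy\in u\mathfrak a_+$, then (F2) gives
$$\lim_{t\to\infty}\varphi_t(is)=b_u\prod_{\alpha\in R_+}\bigl(i\operatorname{sgn}\alpha(uy)\bigr)^{k_\alpha}.$$
By dominated convergence in the Poisson integral, $\varphi_t$ converges to a bounded holomorphic function whose boundary values are this step function. Such a function is constant, by Schwarz reflection. Comparing $s=0$ with large positive $s$ gives $|b_w|=|b_e|\neq0$.

Now apply Proposition 5.1 in case (R), with spectral parameter $iy$ and $\tau=1$. Then $\theta_w=1$, so
$$|v_w(t)|\lesssim\frac{a_w(t)}{a_w(1)}\max_u|E(x,iuy)| .$$
Multiply by $\Pi_t$ and let $t\to\infty$. Since $U(t)\to1$, the left side tends to $|b_w|$ by (F2). By (4.2), $\Pi_ta_w(t)\lesssim1$. Hence
$$\Theta(x,wy)\asymp a_w(1)\lesssim\max_u|E(x,iuy)|$$
for every $w$. ∎

### 6.5 Corollary D

Among the $N$ arcs into which the points $z_a$ cut the circle, one has length at least $2\pi/N$. So we can write $z_a=ce^{ix_a}$ with
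$$|c|=1,\qquad\sum_ax_a=0,\qquad|x_a-x_b|\le2\pi-2\pi/N .$$
By homogeneity, $|E_\eta(z)|=|E_\eta(e^{ix})|$.

Take $R=A_{N-1}$, with positive roots $x_a-x_b$ for $a>b$. The Cherednik eigenvalue equations for $E_\eta$ [BF, §1] show that $E_\eta(e^{ix})=E_\eta(1^N)\,G_\lambda(ix)$, where $\lambda$ is real and $\lambda_a-\lambda_b=\eta_a-\eta_b+O_{N,k}(1)$. Since $x$ is bounded, this shift changes $\Theta$ by a bounded factor. Now apply Theorem C(3) and the inequality $|z_a-z_b|\le|x_a-x_b|$. Averaging over $S_N$ gives the symmetric case. ∎

## References

[An] J.-Ph. Anker, *La forme exacte de l'estimation fondamentale de Harish-Chandra*, C. R. Acad. Sci. Paris 305 (1987).

[AT] J.-Ph. Anker, B. Trojan, *Optimal bounds for the Dunkl kernel in the dihedral case*, J. Funct. Anal. (2025).

[BF] T. H. Baker, P. J. Forrester, *Isomorphisms of type A affine Hecke algebras and multivariable orthogonal polynomials*, Pacific J. Math. 194 (2000).

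[BMMP] F. Brumley, S. Marshall, J. Matz, C. Peterson, *Quantum ergodicity in the Benjamini–Schramm limit for locally symmetric spaces*, arXiv:2604.01075.

[DH] J. Dziubański, A. Hejna, *Upper and lower bounds for the Dunkl heat kernel*, Calc. Var. PDE 62 (2023).

[dJ] M. de Jeu, *The Dunkl transform*, Invent. Math. 113 (1993).

[DKV] J. J. Duistermaat, J. A. C. Kolk, V. S. Varadarajan, *Functions, flows and oscillatory integrals on flag manifolds and conjugacy classes in real semisimple Lie groups*, Compositio Math. 49 (1983).

[DP] C. De Concini, C. Procesi, *Wonderful models of subspace arrangements*, Selecta Math. 1 (1995).

[Du] C. F. Dunkl, *Integral kernels with reflection group invariance*, Canad. J. Math. 43 (1991).

[GS1] P. Graczyk, P. Sawyer, *Sharp estimates for W-invariant Dunkl and heat kernels in the $A_n$ case*, Bull. Sci. Math. (2023).

[GS2] P. Graczyk, P. Sawyer, *A formula and sharp estimates for the Dunkl kernel for the root system $A_2$*, J. Lie Theory (2024).

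[GS3] P. Graczyk, P. Sawyer, *Sharp estimates for the hypergeometric functions related to root systems of type A and of rank 1*, Colloq. Math.

[HS] G. Heckman, H. Schlichtkrull, *Harmonic Analysis and Special Functions on Symmetric Spaces*, Part I, Academic Press, 1994.

[JJLW] Z. Jiang, N. Jing, N. Liu, X. Wang, *Absolute continuity of Dunkl intertwining measures via reflection chains*, arXiv:2611.38408.

[La] L. Langen, *Uniform bounds on the Dunkl kernel*, arXiv:2607.02176.

[Li] X. Li, *An estimate for spherical functions on $SL(3,\mathbb R)$*, arXiv:1910.01048.

[LZ] X. Li, Y. Zhang, *Rootwise estimates for Weyl alternants*, arXiv:2609.32214.

[Ma] S. Marshall, *$L^p$ norms of higher rank eigenfunctions and bounds for spherical functions*, arXiv:1106.0534.

[Mt] A. Matsuo, *Integrable connections related to zonal spherical functions*, Invent. Math. 110 (1992).

[Ne] G. Nenciu, *Linear adiabatic theory. Exponential estimates*, Comm. Math. Phys. 152 (1993).

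[NPP] E. K. Narayanan, A. Pasquale, S. Pusti, *Asymptotics of Harish-Chandra expansions, bounded hypergeometric functions associated with root systems, and applications*, Adv. Math. 252 (2014).

[O1] E. M. Opdam, *Dunkl operators, Bessel functions and the discriminant of a finite Coxeter group*, Compositio Math. 85 (1993).

[O2] E. M. Opdam, *Harmonic analysis for certain representations of graded Hecke algebras*, Acta Math. 175 (1995).

[RJ] M. Rösler, M. de Jeu, *Asymptotic analysis for the Dunkl kernel*, J. Approx. Theory 119 (2002).

[Sch] B. Schapira, *Contributions to the hypergeometric function theory of Heckman and Opdam: sharp estimates, Schwartz space, heat kernel*, Geom. Funct. Anal. 18 (2008).

[Zh] Y. Zhang, *Pointwise character bounds for SU(3)*, arXiv:2604.17589.
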